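\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\g}{\mathfrak g}
\newcommand{\RR}{\mathcal R}
\newcommand{\VV}{\mathcal V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Uniform rigidity of Lyapunov exponents and entropy for geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove rigidity theorems for geodesic flows with constants that do not depend on the volume or the topology of the manifold. Consider closed, strictly $1/4$-pinched negatively curved manifolds of a fixed dimension at least three, with fixed bounds on the curvature and its derivatives. Suppose the curvature is $\e$-far from constant in mean square. We show that any two Liouville Lyapunov exponents then differ by at least $\delta(\e)>0$, and that the topological entropy exceeds the Liouville entropy by at least $\delta(\e)$. The second statement is a uniform form of Katok's entropy conjecture in this class. We also show that the Lyapunov spectrum is continuous under Benjamini--Schramm convergence, and that an ergodic unimodular random manifold with the same bounds has either simple spectrum or constant curvature. The proofs use no periodic orbits, and the isodiametric inequality takes the place of the minimal entropy theorem.
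\end{abstract}
\maketitle

\section{Introduction}

Several theorems recognize a locally symmetric space from an exact equality between invariants of its geodesic flow. Butler \cite{Bu} proved that a closed negatively curved manifold of dimension at least three has constant curvature if each periodic orbit has a single positive Lyapunov exponent. Under $1/4$-pinching he proved the same when the Liouville measure has a single positive exponent. Katok \cite{Kat} conjectured that the Liouville and topological entropies agree only for locally symmetric metrics. After local results of Flaminio \cite{Fl} and Humbert \cite{Hu}, a proof has appeared in the preprint \cite{OAI}.

What can be said when such an equality holds only approximately? A bound on the volume would confine us to a small family of manifolds. Without one, a sequence of approximate solutions has no closed manifold as its limit, and the limit need not have periodic orbits or a lattice to compare with. The exact conclusion also fails, because of the examples of Gromov and Thurston \cite{GT}. We will show that rigidity survives in the mean.

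We begin with some notation. Fix $n\geq 3$, a number $1<b<2$, and positive numbers $C_1,C_2,\dots$. A complete connected Riemannian $n$-manifold is \emph{admissible} if its sectional curvature $K$ and curvature tensor $R$ satisfy
\[
-b^2\leq K\leq -1,\qquad \|\nabla^kR\|\leq C_k\quad (k\geq 1).
\]
A constant is \emph{uniform} if it depends only on $n$, $b$ and $(C_k)$. No bound on volume, diameter or injectivity radius is imposed. Let $M$ be admissible and of finite volume, with geodesic flow $g^t$ on $SM$ and normalized Liouville measure $m$. We write $\la_1(M)\geq\dots\geq\la_{n-1}(M)$ for the positive Lyapunov exponents of $m$. Let $R^\circ$ be the component of $R$ orthogonal to the tensors of constant curvature, and put
\[
\Delta(M)=\frac1{\vol M}\int_M\|R^\circ\|^2.
\]
By Schur's lemma, $\Delta(M)=0$ exactly when $M$ has constant curvature.

\begin{thm}\label{gap}
For every $\e>0$ there is $\delta>0$, depending only on $\e,n,b,(C_k)$, such that every admissible $M$ of finite volume with $\Delta(M)\geq\e$ satisfies
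\[
\la_i(M)-\la_{i+1}(M)\geq\delta,\qquad 1\leq i\leq n-2.
\]
Conversely, if $\la_1(M)-\la_{n-1}(M)\geq\e$ then $\Delta(M)\geq\delta$.
\end{thm}

Thus along any sequence of admissible manifolds of finite volume, if one gap in the spectrum closes then all gaps close. For comparison, \cite[Theorem 1.2]{Bu} gives $\la_1>\la_{n-1}$ for each closed $M$ with $\Delta(M)>0$, and Mitsutani \cite{Mit} obtained simple spectrum for generic $1/4$-pinched metrics. Neither result bounds a gap from below across different manifolds.

Our second theorem concerns the topological entropy $h_{\rm top}$ and the Liouville entropy $h_m$.

\begin{thm}\label{ent}
For every $\e>0$ there is $\delta>0$, depending only on $\e,n,b,(C_k)$, such that every closed admissible $M$ with $\Delta(M)\geq\e$ satisfies
\[
h_{\rm top}(M)-h_m(M)\geq\delta .
\]
\end{thm}

For example, each Pontryagin number of a closed oriented $M$ is at most a uniform multiple of $\Delta(M)\vol M$. So a lower bound on $|\mathrm{signature}(M)|/\vol M$ bounds all of these gaps from below.

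A small Lyapunov gap does not determine the topology: by the converse in Theorem \ref{gap}, the almost hyperbolic manifolds of \cite{GT} have arbitrarily small gaps. Nor does it control the curvature pointwise, as one sees by making a fixed perturbation in one ball of larger and larger hyperbolic manifolds.

Both theorems come from the study of Benjamini--Schramm limits. Let $\Omega$ be the compact space of isometry classes of pairs $(X,e)$, where $X$ is simply connected and admissible and $e$ is an orthonormal frame of $X$. We call a probability measure on $\Omega$ \emph{unimodular} if it is invariant under $O(n)$ and under the frame flow; see Ab\'ert and Biringer \cite{AB} for the relation with the mass transport principle. A finite volume manifold $M$ gives such a measure $\nu_M$, by lifting a random frame to the universal cover. So does a compact foliated space with admissible leaves and an invariant transverse measure. The positive exponents $\la_i$ are defined almost everywhere on $\Omega$.

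\begin{thm}\label{uni}
Let $\nu$ be an ergodic unimodular measure on $\Omega$. Then either $\la_1>\dots>\la_{n-1}$, or $\nu$-almost every $X$ has constant curvature.
\end{thm}

\begin{thm}\label{cont}
Let $M_j$ be admissible manifolds of finite volume such that $\nu_{M_j}\to\nu$ weakly. Then $\la_i(M_j)\to\int\la_i\,d\nu$ for every $i$.
\end{thm}

Our arguments give no rate for $\delta(\e)$, and they need $b<2$. In particular we do not answer the question in \cite{Bu} about removing the pinching hypothesis. At $b=2$ complex hyperbolic manifolds appear, and Theorems \ref{gap}--\ref{uni} become false as stated.

We borrow several ideas. Holonomies and their relation to the boundary at infinity are used as in Kanai \cite{Kan,Kan2}, Kalinin and Sadovskaya \cite{KS}, and Butler \cite{Bu}. We rely on Ledrappier's invariance principle \cite{Led,AV}. For random matrices, it is classical that Zariski density gives simplicity \cite{GM} and that irreducibility gives continuity \cite{FK}. The use of Jensen's inequality on the fibers of $SX$ in Proposition \ref{conf} is modeled on Croke's argument for surfaces \cite{Cr}. Recording a leaf together with a transported density, as we do in Lemma \ref{onecomp}, is also the starting point of \cite{OAI}. We use no result of that paper, nor the minimal entropy theorem \cite{BCG} with which the proofs in \cite{Bu,OAI} end.

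Section \ref{back} collects background. Section \ref{inv} shows that an invariant conformal structure forces constant curvature, and gives a criterion for finding one. Section \ref{trans} proves the transversality statement on which the rest depends. Theorems \ref{gap}, \ref{uni} and \ref{cont} are proved in Section \ref{first}, and Theorem \ref{ent} in Section \ref{second}.

\section{Background on Holonomies and Unimodular Measures}\label{back}

\subsection{Holonomies and affine charts}
Let $X$ be simply connected and admissible, and put $d=n-1$. For $v\in SX$ we write $v_t=g^tv$, and $v^\pm\in\p X$ for the endpoints of its geodesic. The bundles $E^u_v$ and $E^s_v$ are the graphs of symmetric solutions $U,S$ of the Riccati equation on $v^\perp$, with $I\leq U\leq bI$ and $S(v)=-U(-v)$. We identify both bundles with $v^\perp$ by projection. The cocycle $A^t=Dg^t|E^u$ satisfies
\begin{equation}\label{rates}
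e^t|a|\leq|A^ta|\leq e^{bt}|a|,\qquad t\geq0 .
\end{equation}
The differential $\omega$ of the contact form pairs $E^u$ with $E^s$ through $U-S$.

We use the following standard consequences of $b<2$. The references treat compact manifolds, but their proofs use only \eqref{rates} and bounds on derivatives of the flow. ``Uniformly smooth'' means that each derivative has a uniform bound on sets of bounded diameter.

\begin{enumerate}
\item[(H1)] $E^u$ and $E^s$ are $C^1$ with uniformly bounded derivatives \cite{HP}. The leaves of $W^u,W^s,W^{cu},W^{cs}$ are uniformly smooth.
\item[(H2)] For $w\in W^*(v)$, $*=s,u$, there are linear \emph{holonomies} $h^*_{vw}:E^u_v\to E^u_w$. They compose along leaves, commute with $A^t$, and differ from the identity by $O(\dist(v,w))$ in local coordinates. These properties determine them \cite{KS}. Let $h^{cs}$ be the extension of $h^s$ by the flow. Then $h^{cs}$ is the derivative of the center stable holonomy between unstable leaves. The corresponding holonomies of $E^s$ are the $\omega$-duals of those of $E^u$.
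\item[(H3)] There are uniformly smooth diffeomorphisms $\Psi_v:W^u(v)\to E^u_v$ with $\Psi_v(v)=0$, $D_w\Psi_v=h^u_{wv}$ and $\Psi_{v_t}g^t=A^t\Psi_v$ \cite{Sad}.
\end{enumerate}

The charts $\Psi_v$ make each unstable leaf an affine space. We use them to regard tensor fields on $W^u(v)$ as functions on $E^u_v$. Parallel, that is $h^u$-invariant, fields are then the constants, and it makes sense to speak of polynomial fields. The affine volume on a leaf is the conditional measure of Liouville measure. Let $B(v)\subset W^u(v)$ be the unit ball of the chart $\Psi_v$, and let $B_t(v)=g^{-t}B(v_t)$.

The map $w\mapsto w^+$ identifies $W^u(v)$ with $\p X\setminus\{v^-\}$. These maps give $\p X$ a $C^1$ structure. If $v^-\neq v'^-$, the transition $T_{vv'}$ from the chart $\Psi_v$ to the chart $\Psi_{v'}$ is an \emph{inversion}. By this we mean a $C^1$ diffeomorphism $\R^d\setminus\{p\}\to\R^d\setminus\{q\}$ which extends to a homeomorphism of spheres with $p\mapsto\infty$ and $\infty\mapsto q$. At corresponding points $w,w'$ its derivative is
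\begin{equation}\label{DT}
DT_{vv'}=h^u_{w'v'}\,h^{cs}_{ww'}\,h^u_{vw}.
\end{equation}

\begin{lem}\label{approx}
Let $v'\in W^s(v)$ and $\theta<1$. For large $t$ put $T_t=T_{v_tv'_t}$, and let $\widetilde T_t$ be the nearest point projection $B(v_t)\to W^u(v'_t)$, written in affine charts. There is a matrix valued affine function $L_t$ such that
\[
\|DT_t-L_t\|+\|D\widetilde T_t-L_t\|=O(e^{-\theta t})\quad\text{on }B(v_t).
\]
\end{lem}

\begin{proof}
The maps $\widetilde T_t$ are uniformly smooth. By (H1), (H2) and \eqref{DT}, they differ from $T_t$ by $O(e^{-t})$ in $C^1$. We have $T_{t+1}=A'T_tA^{-1}$, where $A=A^1_{v_t}$ and $A'=A^1_{v_t'}$. So $\widetilde T_{t+1}-A'\widetilde T_tA^{-1}$ is $O(e^{-t})$ in $C^0$ and bounded in every $C^k$. By interpolation it is $O(e^{-\theta t})$ in $C^3$. Hence
\[
\|D^3\widetilde T_{t+1}\|\leq e^{b-3}\|D^3\widetilde T_t\|+O(e^{-\theta t}).
\]
Since $3-b>1$, this gives $\|D^3\widetilde T_t\|=O(e^{-\theta t})$. Take for $L_t$ the first order Taylor polynomial of $D\widetilde T_t$.
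\end{proof}

\subsection{Unimodular measures}
We give $\Omega$ the topology of local smooth convergence of metrics in the normal coordinates determined by the frame. It is compact and metrizable. The objects above are locally uniform limits of objects determined by bounded pieces of $X$, so they vary continuously on $\Omega$. Unimodular measures form a weakly compact set.

A family of objects indexed by $v\in SX$, for varying $X$, is \emph{natural} if it is preserved by isometries and its expression in frames is Borel on $\Omega$. Natural functions are the $O(d)$-invariant Borel functions on $\Omega$. We call $\nu$ \emph{ergodic} if every flow invariant natural function is almost everywhere constant.

\begin{lem}\label{hopf}
Let $\nu$ be unimodular. A natural property holds $\nu$-almost everywhere if and only if it holds Lebesgue almost everywhere on $SX$ for almost every $X$. The ergodic components of $\nu$ are unimodular.
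\end{lem}

\begin{proof}
Rotate a frame at random, flow for an exponentially distributed time, and rotate at random again. This preserves $\nu$, and it sends each frame of $X$ to a measure in the Lebesgue class on the frame bundle. The first assertion follows.

The forward and backward Birkhoff averages of a continuous natural function therefore agree almost everywhere on $SX$, for almost every $X$. They are constant along the $C^1$ foliations $W^{cs}$ and $W^u$ respectively, hence almost everywhere constant on $SX$. So flow invariant natural functions are $O(n)$-invariant, and conditioning on them preserves unimodularity.
\end{proof}

Invariance of a measurable object is always meant almost everywhere, and we use Fubini's theorem for the invariant foliations without comment. We also use Poincar\'e recurrence in two forms. A natural function which converges along an orbit almost surely equals its limit, and one which is monotone along orbits is almost surely constant along them.

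\section{Inversions and Conformal Structures}\label{inv}

Recall that the prolongation $\g^{(k)}$ of $\g\subset\mathfrak{gl}(d,\R)$ consists of the homogeneous polynomial vector fields of degree $k+1$ whose derivative takes values in $\g$. The algebra has \emph{finite type} if some $\g^{(k)}$ vanishes. We need Cartan's classification for irreducible $\g$, in the following form \cite{KN,SS}.
\begin{itemize}
\item If $\g$ has infinite type, then it contains $\mathfrak{sl}(d,\R)$, or preserves a symplectic form up to scale, or commutes with a complex structure.
\item If $\g$ has finite type and $\g^{(1)}\neq0$, then $\g^{(2)}=0$ and $\mathfrak l=\R^d\oplus\g\oplus\g^{(1)}$ is a simple graded Lie algebra.
\end{itemize}

\begin{lem}\label{inversion}
Let $G$ be a closed connected subgroup of $GL(d,\R)$, $d\geq2$, and let $T$ be an inversion with $DT\in G$ everywhere. Then $G$ is irreducible, and it either contains $SL(d,\R)$ or preserves a unique conformal structure.
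\end{lem}

\begin{proof}
Suppose $G$ preserves a subspace $W$ with $0<\dim W<d$. On each translate of $W$ that misses $p$, the map $T$ is constant modulo $W$. Going to infinity shows that the constant is $q$. Then $T$ maps an open set into $q+W$, which is impossible. So $G$ is irreducible, and hence it preserves at most one conformal structure.

If $G$ preserves a complex structure then $T$ is holomorphic. Hartogs' theorem forces $d=2$, and $G$ is conformal. Suppose $d\geq4$ and $G$ preserves a symplectic form $\beta$ up to scale. Then $T^*\beta=f\beta$ is closed as a current, so $f$ is constant. Thus $T$ has constant Jacobian, which is impossible near $p$. When $d=2$, an irreducible $\g$ either contains $\mathfrak{sl}(2,\R)$ or commutes with a complex structure. It remains to treat $\g$ of finite type.

Such an algebra contains no matrix of rank one, and this makes $T$ smooth. To see it near $x_0$, normalize $DT(x_0)=I$. Near $I$ the group $G$ is the zero set of a smooth map $\Phi$ into $\g^\perp$ whose derivative at $I$ is the orthogonal projection. The system $\operatorname{div}\Phi(DT)=0$ then satisfies the Legendre--Hadamard condition near $x_0$, so its $C^1$ weak solutions are smooth \cite[Chapter 6]{Mor}.

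Since $T$ is not affine, $(DT)^{-1}D^2T$ gives a nonzero element of $\g^{(1)}$. Now $T$ induces an automorphism of the simple algebra $\mathfrak l$, which carries the isotropy algebra of $x$ to that of $T(x)$. These isotropy algebras form the open Bruhat cell $\R^d$ of a flag manifold of $\mathfrak l$. So $T$ extends to a diffeomorphism of the flag manifold. The extension sends the whole complement of $\R^d$ to $q$. There are therefore just two Bruhat cells, and $\mathfrak l$ has real rank one. Then $\g$ is the sum of a compact algebra and the scalars.
\end{proof}

\begin{prop}\label{conf}
Let $\nu$ be ergodic and unimodular. Suppose $E^u$ has a natural conformal structure that is invariant under the flow, $h^s$ and $h^u$. Then almost every $X$ has constant curvature.
\end{prop}

\begin{proof}
\emph{The boundary.} Fix a typical $X$. By \eqref{DT}, for almost every pair of leaves the transition map is conformal between constant conformal structures. It is therefore M\"obius, by Liouville's theorem if $d\geq3$ and by removal of singularities if $d=2$. So we can identify $\p X$ with the round sphere $S^d$ in such a way that, for almost every $\eta$, the affine chart of $\p X\setminus\{\eta\}$ is stereographic projection.

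Regard $\omega$ as a continuous pairing $\omega_{\xi\eta}$ of $T_\xi S^d$ with $T_\eta S^d$, $\xi\neq\eta$. The flip $v\mapsto -v$ shows that $\omega_{\eta\xi}$ is its transpose. By (H2), pairing with a fixed vector at $\eta$ gives a $1$-form in $\xi$ which is constant in the stereographic chart from $\eta$. By continuity this holds for every $\eta$. The same is true of $\omega^0=\p_\xi\p_\eta\log|\xi-\eta|^2$. In a flat chart $\omega^0=-2|\xi-\eta|^{-2}r_u$, where $r_u$ is the reflection in the direction $u$ of $\xi-\eta$. Thus
\[
\omega_{\xi\eta}=\omega^0_{\xi\eta}N_\eta,\qquad r_uN_\eta=N_\xi^{T}r_u,
\]
for a continuous matrix function $N$. Letting $\xi\to\eta$ gives $N^T=r_uNr_u$ for all $u$. Hence $N$ is a real scalar if $d\geq3$ and a complex scalar if $d=2$, and the displayed equation shows that it is constant.

When $d=2$, the form $\omega$ is thus the real part of $c\,(\xi-\eta)^{-2}d\xi\wedge d\eta$ for some $c\in\C$. A fiber $S_yX$ is Lagrangian. It is homotopic to the graph of the antipodal map, on which $(\xi-\eta)^{-2}d\xi\wedge d\eta$ has nonzero imaginary integral. So $c$ is real. In all cases $\omega$ is a constant multiple of $\omega^0$.

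By Stokes' theorem, the integral of $\omega$ over a product of two disjoint arcs is, up to sign, the mixed difference of $2(\xi|\eta)_y$ at the corners. Here $(\xi|\eta)_y$ is the Gromov product at $y\in X$. So for some constant $k$, the symmetric function $2k(\xi|\eta)_y+\log|\xi-\eta|^2$ has vanishing mixed differences. Using chordal distance on $S^d$, we obtain a positive continuous function $\rho_y$ with
\begin{equation}\label{mob}
e^{-2k(\xi|\eta)_y}=\tfrac14\rho_y(\xi)\rho_y(\eta)|\xi-\eta|^2,\qquad \omega=\pm\omega^0/k .
\end{equation}
Letting $\eta\to\xi$ shows that $k>0$. The number $k$ and the metric $\rho_y|d\xi|$ do not depend on the choice of round metric. By ergodicity $k$ is constant.

\emph{A volume bound.} We claim that
\begin{equation}\label{isod}
\int_{S^d}\rho_y^d\leq\vol S^d .
\end{equation}
In hyperbolic $n$-space let $K_t$ be the set of points with polar coordinates $(s,\xi)$, $s\leq t+\log\rho_y(\xi)$. The left side of the first equation in \eqref{mob} is at most $1$. So the distance $D$ between two points of $K_t$ satisfies
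\[
\cosh D=\cosh(s-s')+\tfrac12\sinh s\sinh s'\,|\xi-\xi'|^2\leq O(e^t)+\tfrac12e^{2t}.
\]
Thus $K_t$ has diameter at most $2t+o(1)$. The isodiametric inequality \cite{BS} says that balls have the largest volume among subsets of hyperbolic space of given diameter. Dividing by the volume of the ball of radius $t$ and letting $t\to\infty$ gives \eqref{isod}.

\emph{Conclusion.} For $v\in S_yX$ let $\varphi(v)$ be the Jacobian of the map $S_yX\to(\p X,\rho_y|d\xi|)$, $v\mapsto v^+$. This is a natural function. We compute $|\det\omega|$ at $(v^+,v^-)$ in two ways. The Gromov product vanishes there, so by \eqref{mob} the determinant is $(2k)^{-d}$ in the metric $\rho_y|d\xi|$. A vertical vector $a$ has unstable and stable components $\pm(U-S)^{-1}a$, so the determinant is $\det(U-S)^{-1}$ in the metric of $S_yX$. Therefore
\[
\varphi(v)\varphi(-v)=\det\Big(\frac{U-S}{2k}\Big)^{-1}.
\]
By \eqref{isod} and Jensen's inequality, $\log\varphi$ has nonpositive mean on each fiber. Hence
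\begin{equation}\label{logdet}
\int\log\det\frac{U-S}{2k}\,d\nu\geq0 .
\end{equation}

The volume of $\rho_y|d\xi|$ has density $\hat\varphi=\varphi\det(U-S)$ on $E^u_v$, and \eqref{mob} gives $\hat\varphi(v_t)\det A^t=e^{dkt}\hat\varphi(v)$. By recurrence and the ergodic theorem, $\int\tr U\,d\nu=dk$. The flip gives $\int\tr(U-S)\,d\nu=2dk$. For a positive symmetric matrix $P$ we have $\log\det P\leq\tr P-d$, with equality only at $I$. So \eqref{logdet} forces $U-S=2kI$. Subtracting the two Riccati equations gives $U^2=S^2$. Hence $U=kI$ and the curvature is $-k^2$.
\end{proof}

\section{Transversality of the Past and the Future}\label{trans}

In this section $\nu$ is ergodic, unimodular, and \emph{not} concentrated on manifolds of constant curvature. A space on which $GL(d,\R)$ acts and the bundle associated to $E^u$ with that fiber are denoted by the same letter.

Large tensor powers of $A^t$ are not fiber bunched. The next lemma gets around this: an invariant section stays in one orbit, and along an orbit only the adjoint representation matters.

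\begin{lem}\label{orbit}
Let $\mathcal Y$ be a rational representation of $GL(d,\R)$, or a Grassmannian of one. Let $Y$ be a natural flow invariant section of $\mathcal Y$.
\begin{enumerate}
\item Suppose that on almost every unstable leaf $Y$ is $C^1$ on an open set of full measure. Then its derivative with respect to $h^u$ vanishes there. The same holds for stable leaves and $h^s$.
\item Let $\theta>b-1$. Suppose that for almost every $v$ and almost every $v'\in W^s(v)$,
\[
\dist\big(h^sY(v'_t),Y(v_t)\big)=O(e^{-\theta t})
\]
for $t$ in a set of positive upper density. Then $Y$ is $h^s$-invariant.
\item If $Y$ is invariant under $h^s$ and $h^u$, then $Y(v)$ is fixed by $SL(E^u_v)$.
\end{enumerate}
\end{lem}

\begin{proof}
The orbits in $\mathcal Y$ are locally closed submanifolds, so the orbit space is countably separated. By ergodicity $Y$ takes values in a single orbit.

(1) The derivative is almost everywhere tangent to this orbit. So it is a natural flow invariant section of $\operatorname{Hom}(E^u,\mathfrak{gl}(E^u)/\mathfrak{stab}\,Y)$. By \eqref{rates} its norm at $v_t$ is at most $e^{(b-2)t}$ times its norm at $v$. It vanishes by recurrence. For stable leaves reverse time.

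(2) There is a natural function $r>0$ such that each point $Y'$ of the orbit within $r(v)$ of $Y(v)$ equals $PY(v)$ with $\|P-I\|\leq\dist(Y',Y(v))/r(v)$. By the ergodic theorem, $r(v_t)$ is bounded below along an unbounded sequence of the given times. Along it $h^sY(v'_t)=P_tY(v_t)$ with $\|P_t-I\|=O(e^{-\theta t})$. Thus
\[
h^sY(v')=(A^t)^{-1}P_tA^t\,Y(v),\qquad \|(A^t)^{-1}P_tA^t-I\|=O(e^{(b-1-\theta)t})\to0 .
\]

(3) By \eqref{DT} and continuity, for almost every pair of leaves $DT_{vv'}$ carries $Y(v)$ to $Y(v')$ at every point. Its domain is connected. So after composition with a linear map, $DT_{vv'}$ lies in the identity component $G$ of the stabilizer of $Y(v)$. If $G$ did not contain $SL(E^u_v)$, it would preserve a unique conformal structure by Lemma \ref{inversion}. That structure would inherit all the invariances of $Y$, contrary to Proposition \ref{conf}.
\end{proof}

Let $\RR$ be an irreducible rational representation. A \emph{polynomial system} is a natural family of linear spaces $\VV_v$ of polynomial sections of $\RR$ along $W^u(v)$, of bounded degree, which depends only on the leaf and is flow invariant. Its \emph{value bundle} is $V_v=\{P(v):P\in\VV_v\}$. Along a leaf $V$ is given by a rational map. By Lemma \ref{orbit}(1) this map is constant, so $V$ is parallel and all sections in $\VV$ take values in it.

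\begin{prop}\label{nc}
Let $Z$ be a natural proper subbundle of $\RR$ which is invariant under the flow and $h^s$. Then on almost every unstable leaf, every nonzero parallel section of $\RR$ lies outside $Z$ almost everywhere.
\end{prop}

\begin{proof}
For a nonzero parallel section consider the proportion of $B(v)$ on which it lies in $Z$. This is upper semicontinuous in the section, so it has a maximum $q(v)$. The sets $g^tB(v_{-t})$ exhaust $W^u(v)$. It therefore suffices to prove that $q=0$ almost everywhere. Suppose this fails.

If $s\geq t$ and $B_s(w')$ meets $B_t(w)$, then $B_s(w')\subset B_{t-C}(w)$ for a uniform $C$. The volumes of $B_{t-C}(w)$ and $B_t(w)$ are uniformly comparable. So the Vitali covering lemma and the Lebesgue density theorem hold for these ellipsoids. At a density point $w$ of the set where a parallel section lies in $Z$, we have $q(w_t)\to1$. By Lemma \ref{hopf}, recurrence and ergodicity, $q=1$ almost everywhere.

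Choose $j$ and $N$ such that $(\det L)^j$ times the action of $L^{-1}$ on $\RR$ is polynomial of degree at most $N$ in $L$. Let $\VV_v$ be the space of polynomial sections of degree at most $N$ which lie in $Z$ almost everywhere on $B(v)$. It is nonzero since $q=1$. For $t\geq0$ the flow carries $\VV_v$ into $\VV_{v_t}$, and by recurrence the dimensions agree. So these sections lie in $Z$ on the whole leaf, and $\VV$ is a polynomial system. Its value bundle satisfies $0\neq V\subset Z$.

We show that $V$ is $h^s$-invariant, which contradicts Lemma \ref{orbit}(3). By finite dimensionality there is a natural function $\kappa<\infty$ with
\begin{equation}\label{gram}
\dist(P,\VV_v)\leq\kappa(v)\operatorname*{ess\,sup}_{B(v)}\dist(P,Z)
\end{equation}
for all $P$ of degree at most $N$. Take a typical pair $v'\in W^s(v)$ and a unit vector $a\in V_{v'_t}$. By \eqref{DT}, the section $(DT_t)^{-1}a$ lies in $Z$ almost everywhere on $B(v_t)$. By Lemma \ref{approx} the polynomial section
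\[
P(x)=\Big(\frac{\det L_t(x)}{\det L_t(0)}\Big)^jL_t(x)^{-1}a
\]
is within $O(e^{-\theta t})$ of $Z$, and $P(0)=h^sa+O(e^{-\theta t})$. At times when $\kappa(v_t)$ is bounded, \eqref{gram} puts $h^sa$ within $O(e^{-\theta t})$ of $V_{v_t}$. Lemma \ref{orbit}(2) applies with any $\theta\in(b-1,1)$.
\end{proof}

\section{Proof of Theorems \ref{gap}, \ref{uni} and \ref{cont}}\label{first}

We use the invariance principle in the following form \cite{Led}, \cite[Theorem B]{AV}. Consider an invertible measure preserving map of a Lebesgue probability space, and a decreasing $\sigma$-algebra $\mathcal B$ whose iterates generate. Let a $\mathcal B$-measurable matrix cocycle be bounded, with bounded inverse and a single Lyapunov exponent. Then every invariant family of probability measures on projective space is $\mathcal B$-measurable modulo null sets.

Let $\nu$ be ergodic and unimodular, and let $E\subset E^u$ be an Oseledets space. Let $E^+$ and $E^-$ be the sums of the faster and of the slower Oseledets spaces in $E^u$. Then $E^+$ and $E^+\oplus E$ are $h^u$-invariant, while $E^-$ and $E\oplus E^-$ are $h^s$-invariant. Passing to quotients, both holonomies act on $E$.

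\begin{lem}\label{ip}
There is a natural family of probability measures $\mu_v$ on $\mathbb PE_v$ which is invariant under the flow and both holonomies.
\end{lem}

\begin{proof}
A natural flow invariant family exists because $O(d)\times\R$ is amenable. We prove that any such family is $h^s$-invariant. Reversing time gives $h^u$-invariance.

Let $v$ be distributed by $\nu$. For $i\in\mathbb Z$ choose independently $w_i\in W^s(v_i)$, with density proportional to $(1-\dist(v_i,\cdot))_+$ on the leaf, and a uniformly random frame $e_i$ with first vector $w_i$. The isometry class of $(X,(e_i)_{i\in\mathbb Z})$ has a shift invariant law, and it determines $v=\lim g^iw_{-i}$. Let $\mathcal B$ be generated by the isometry class of $(X,(e_i)_{i\geq0})$.

Trivialize $(E\oplus E^-)/E^-$ at $w_0$ isometrically, by a Borel function of $(X,e_0)$. The cocycle $h^{cs}_{w_0w_1}$ on this quotient is $\mathcal B$-measurable, has a single exponent, and preserves the family $h^s_{vw_0}\mu_v$. So that family is almost surely a function of $(X,(e_i)_{i\geq0})$.

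Now take typical $v,v'$ close together on one stable leaf. The two resulting laws of $(e_i)_{i\geq0}$ are at total variation distance at most $C\sum_{i\geq0}\dist(v_i,v_i')<1$. Some sequence is therefore typical for both, and it gives $h^s_{vw_0}\mu_v=h^s_{v'w_0}\mu_{v'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uni}]
Suppose the curvature is not constant and $\dim E\geq2$. We first attach to $\mu_v$ a nonzero proper algebraic cone $\mathcal C_v\subset E_v\otimes\C$ defined over $\R$.

If $\mu_v$ charges a proper subspace, consider the charged subspaces of least dimension. Finitely many of them have maximal mass, and we let $\mathcal C_v$ be the union of their complexifications. Otherwise $\int\log(|a|_\tau/|a|)\,d\mu_v(a)$ has a unique minimum among inner products $\tau$ of fixed determinant \cite{Ty}. Its conformal class depends equivariantly on $\mu_v$, and we let $\mathcal C_v$ be its null cone. In either case $\mathcal C$ is invariant under the flow and both holonomies.

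Choose $k$ such that a nonzero real form of degree $k$ vanishes on $\mathcal C_v$. Put $j=\dim E^+$. Let $\RR\subset S^k\Lambda^{j+1}\R^d$ be the irreducible representation spanned by $k$th powers of decomposable vectors. Let $f$ span $\Lambda^jE^+$. The real points of the span of the vectors $(f\wedge a)^k$, $a\in\mathcal C_v$, form a nonzero parallel subbundle $V$ of $\RR$.

Contraction with a volume form of $E^u/(E\oplus E^-)$, followed by reduction modulo $E^-$, is a linear map $\pi:\Lambda^{j+1}E^u\to E$. It is invariant under the flow and $h^s$ up to scale, and $\pi(f\wedge a)$ is a fixed nonzero multiple of $a$. Each nonzero form $Q$ of degree $k$ vanishing on $\mathcal C_v$ gives a nonzero linear functional $Q\circ\pi$ on $\RR$. The common kernel $Z$ of these functionals is proper, is invariant under the flow and $h^s$, and contains $V$. This contradicts Proposition \ref{nc}.
\end{proof}

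\begin{proof}[Proof of Theorem \ref{cont}]
Fix $i$ and put $\Lambda=\la_1+\dots+\la_i$. We write $A^T$ also for its action on $\Lambda^iE^u$. Define
\[
D_T(v)=\max_a\frac1{\vol B(v)}\int_{B(v)}\frac1T\log\frac{\|A^T_w\|\,|a(w)|}{|A^T_wa(w)|}\,dw,
\]
where $a$ runs over nonzero parallel sections of $\Lambda^iE^u$. The functions $D_T$ are continuous on $\Omega$, nonnegative, and uniformly bounded.

We claim that $D_T\to0$ almost everywhere for $\nu$. We may assume that $\nu$ is ergodic, and the claim is trivial in constant curvature. Otherwise apply Proposition \ref{nc} to the bundle $Z$ of vectors with forward exponent less than $\Lambda$. Let $a_T$ be unit maximizers, and pass to a subsequence with $a_T\to a$. For almost every $w$ we have $a(w)\notin Z_w$, so $a_T(w)$ stays away from $Z_w$ and the integrand tends to $0$. Dominated convergence proves the claim.

Next, every admissible $M$ of finite volume satisfies
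\begin{equation}\label{finite}
0\leq\frac1T\int\log\|A^T\|\,d\nu_M-\Lambda(M)\leq C\int D_T\,d\nu_M
\end{equation}
with $C$ uniform. This is again trivial in constant curvature. Otherwise $\nu_M$, which is ergodic by the proof of Lemma \ref{hopf}, has simple spectrum by Theorem \ref{uni}. So the top Oseledets space of $\Lambda^iE^u$ is a parallel line $\ell$. The middle term of \eqref{finite} is the integral of $f=T^{-1}\log(\|A^T\|/\|A^T|\ell\|)\geq0$. The mean of $f$ over $B(v)$ is at most $D_T(v)$. The conditional measures of $m$ are the affine volumes. So by Fubini's theorem and (H3), the integral of this mean is at least $C^{-1}\int f\,dm$. This proves \eqref{finite}.

Apply \eqref{finite} to $M_j$, let $j\to\infty$, and then let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
If the first assertion fails, there are $i$ and $M_j$ with $\Delta(M_j)\geq\e$ and $\la_i(M_j)-\la_{i+1}(M_j)\to0$. Pass to a subsequence with $\nu_{M_j}\to\nu$. By Theorem \ref{cont}, $\la_i=\la_{i+1}$ almost everywhere for $\nu$. By Theorem \ref{uni}, applied to the ergodic components, almost every $X$ has constant curvature. As $\|R^\circ\|^2$ is continuous on $\Omega$, we get $\Delta(M_j)\to0$, a contradiction.

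Conversely, if $\Delta(M_j)\to0$ then every limit $\nu$ is concentrated on manifolds of constant curvature, by Lemma \ref{hopf} and Schur's lemma. Theorem \ref{cont} gives $\la_1(M_j)-\la_{n-1}(M_j)\to0$.
\end{proof}

\section{Proof of Theorem \ref{ent}}\label{second}

We first pass the entropy hypothesis to the limit, where it becomes an identity for the Jacobians of holonomies. This identity makes one component of $E^s$ smooth along unstable leaves. The method of Section \ref{trans} then makes all components smooth.

Let $v'\in W^s(v)$ be close to $v$. For $w\in B(v)$ let $\tau(w)$ be the time for which $W^s(g^{\tau(w)}w)$ meets $W^u(v')$. Call $X$ \emph{$h$-balanced} if
\begin{equation}\label{bal}
\log|\det DT_{vv'}|-h\tau
\end{equation}
is constant on $B(v)$ for all $v$ and all $v'\in W^s(v)$ within a small uniform distance $r_0$.

\begin{lem}\label{limit}
Let $M_j$ be closed and admissible. Suppose $h_{\rm top}(M_j)$ and $h_m(M_j)$ both tend to $h$, and $\nu_{M_j}\to\nu$. Then $\nu$-almost every $X$ is $h$-balanced.
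\end{lem}

\begin{proof}
Fix $M=M_j$. On an unstable leaf let $dw$ be an affine volume and $\varrho$ the Riemannian distance. Define
\[
k(v,u)=\frac{e^{-\varrho(v,u)}}{\int e^{-\varrho(v,w)}dw},\qquad
p(v,w)=\int\frac{k(v,u)k(w,u)}{\int k(w',u)\,dw'}\,du .
\]
Then $p$ is symmetric, $\int p(v,w)\,dw=1$, and $\log p$ is $2$-Lipschitz in each variable. By \eqref{rates} and (H3), volumes of balls and the Riemannian density of $dw$ are controlled by uniform polynomials in the distance. So $p(v,w)\,dw$ has uniformly exponential tails.

Let $\mu$ be the Margulis measure on unstable leaves \cite{Mar}. The flow $g^t$ multiplies it by $e^{h_{\rm top}t}$, and center stable holonomy multiplies it by $e^{h_{\rm top}\tau}$. Define smoothed measures
\[
\mu_0=f_0\,dw,\quad f_0(v)=\int p(v,w)\,d\mu(w),\qquad \mu_T=e^{-h_{\rm top}T}g^{-T}_*\mu_0=f_T\,dw .
\]
The Riemannian density of $\mu_0$ is positive and continuous on $SM$. So Pesin's formula gives
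\[
\int\log(f_0/f_T)\,dm=(h_{\rm top}-h_m)T.
\]
The measure $\mu_T$ is obtained from $\mu$ by random displacements with exponential tails at scale $e^{-T}$. Hence for large $T$,
\[
c_T(v):=\int p(v,w)f_T(w)\,dw=(1+O(e^{-T}))f_0(v).
\]
The measure $p(v,w)\,dw\,dm(v)$ on pairs is symmetric, so $\log(f_0(v)/f_0(w))$ has integral zero. Combining these facts,
\[
\iint p(v,w)\log\frac{c_T(v)}{f_T(w)}\,dw\,dm(v)=(h_{\rm top}-h_m)T+O(e^{-T}),
\]
with a uniform error term.

Choose $T=T_j\to\infty$ so slowly that the right side tends to zero. The inner integral is the relative entropy of $p(v,\cdot)\,dw$ with respect to $p(v,\cdot)\mu_T/c_T(v)$. By Pinsker's inequality, for $v$ outside a set of measure $o(1)$, a multiple of $\mu$ is weakly $o(1)$-close to affine volume on bounded parts of $W^u(v)$.

If this holds at both $v$ and $v'$, compare the effect of holonomy on the two measures. Since the functions \eqref{bal} are equicontinuous, \eqref{bal} has oscillation $o(1)$ on $B(v)$. The mean of this oscillation over $v'$ is a continuous function of $v\in\Omega$, and its $\nu_{M_j}$-integral tends to zero. So it vanishes $\nu$-almost everywhere. Lemma \ref{hopf} and continuity finish the proof.
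\end{proof}

By Lemma \ref{limit} and the compactness argument used for Theorem \ref{gap}, it remains to derive a contradiction from the following assumption:
\begin{equation}\label{ass}
\begin{gathered}
\text{$\nu$ is ergodic and unimodular, and almost every $X$}\\
\text{is $h$-balanced and has nonconstant curvature.}
\end{gathered}
\end{equation}

We encode $E^s$ along an unstable leaf by $(U-S)^{-1}$, viewed as a section of $S^2E^u$. Let $\zeta_v$ be this section in the chart $\Psi_v$. Let $\gamma_v$ be the inverse Riemannian metric of the leaf in the same chart; it is uniformly smooth. The Riccati equations show that $(A^t)^{-1}\cdot(U-S)^{-1}(v_t)$ has $t$-derivative $-(A^t)^{-1}\cdot I$, where the dot is the action on $S^2E^u$. Hence
\begin{equation}\label{zeta}
\zeta_v(x)=\int_0^\infty(A^s_v)^{-1}\cdot\gamma_{v_s}(A^s_vx)\,ds .
\end{equation}
Define $\zeta^\circ_v$ by extending the integral to all $s\in\R$, subtracting from the integrand its cubic Taylor polynomial when $s<0$. Since $2b<4$, the added part converges and $\zeta^\circ_v-\zeta_v$ is uniformly smooth. Modulo cubic polynomials, $\zeta^\circ$ depends only on the leaf and is flow invariant.

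A \emph{test of order $k$} on a subset of a leaf is a finitely supported signed measure $\sigma$, of total variation at most $1$, that annihilates polynomials of degree at most $k$.

\begin{lem}\label{onecomp}
Assume \eqref{ass}. For almost every $v$ there is a nonzero $Q\in S^2(E^u_v)^*$ such that $\langle Q,\zeta^\circ_v\rangle$ is a polynomial on $B(v)$.
\end{lem}

\begin{proof}
Fix a typical $v$ and put $\epsilon=e^{-\la_dt}$. We write $O^*(\epsilon^a)$ for a quantity bounded by $e^{o(t)}\epsilon^a$ as $t\to\infty$. By Oseledets' theorem,
\begin{equation}\label{temp}
\|(A^{s'-s}_{v_s})^{-1}\|\leq e^{-\la_d(s'-s)+o(t)},\qquad 0\leq s\leq s'\leq t.
\end{equation}
By (H2) the same holds uniformly for $v'\in W^s_{loc}(v)$. In particular $B_t(v')$ has diameter $O^*(\epsilon)$.

\emph{Step 1: an identity between leaves.} Transport the affine volume of $W^u(v)$ to nearby leaves by center stable holonomy, with the factor $e^{h\tau}$. As $X$ is $h$-balanced, the result is an affine volume on every nearby leaf. So the logarithm $F$ of its Riemannian density is uniformly smooth along $W^{cu}$. The $\omega$-dual density on $E^s$ is also invariant under both holonomies. Its logarithm $F'$ is therefore uniformly smooth along $W^{cs}$. We have
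\begin{equation}\label{FF}
F+F'=\log\det(U-S),
\end{equation}
and consequently $F$ and $F'$ are $C^1$.

Take a smooth transversal to the flow containing $W^u_{loc}(v)$ and $W^s_{loc}(v)$. Choose coordinates $(x,y)$ on it that restrict to the affine charts on these two axes. The center unstable leaf through $(0,y)$ cuts out a graph $\{(\cdot,f_y(\cdot))\}$. The center stable leaf through $(x,0)$ cuts out a graph $\{(g_x(\cdot),\cdot)\}$. Let $\Lambda^u,\Lambda^s$ be the slopes of these graphs at a point $z$. Up to a constant, $\det(U-S)$ is the symplectic volume of a product of unit cubes in $E^u$ and $E^s$. Thus
\[
\log\det(U-S)=\log\det(I-\Lambda^u\Lambda^s)+G(z,\Lambda^u)+G'(z,\Lambda^s)
\]
with $G,G'$ smooth. Let $\phi_y$ be $F-G$ on the graph of $f_y$, and $\psi_x$ be $F'-G'$ on the graph of $g_x$. Put $\mathbf u(y)=(f_y,\phi_y)$ and $\mathbf s(x)=(g_x,\psi_x)$. These are bounded in every $C^k$. Define
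\[
\mathcal E\big((f,\phi),(g,\psi)\big)=\log\det\big(I-Df(z_1)Dg(z_2)\big)-\phi(z_1)-\psi(z_2),
\]
where $(z_1,z_2)$ is the intersection of the two graphs. This is a $C^5$ function near $(\mathbf u(0),\mathbf s(0))$ in $C^7\times C^7$. Equation \eqref{FF} says that
\begin{equation}\label{E}
\mathcal E(\mathbf u(y),\mathbf s(x))=0 .
\end{equation}

\emph{Step 2: first order expansion.} We claim that on $B_t(v)$, in the $C^7$ norm,
\begin{equation}\label{exp}
\mathbf s(x)=\mathbf s(0)+\ell(x)+\mathbf r(x),\qquad \ell(x)=O^*(\epsilon),\quad \mathbf r(x)=O^*(\epsilon^2),
\end{equation}
with $\ell$ linear.

Let $v'=(0,y)$ and split \eqref{zeta} at $s=t$. The tail is $(A^t)^{-1}\cdot\zeta_{v'_t}(A^tx)$, and $\zeta$ is uniformly $C^1$. Apply Taylor's formula to the other part and use \eqref{temp}. We find that on $B_{t-C}(v')$ the function $\zeta_{v'}$ differs from its first order Taylor polynomial by $O^*(\epsilon^2)$.

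Let $u$ be $\Lambda^s$ or $F'-G'$, written in flow box coordinates. On $W^u(v')$ it is a smooth function of the point and of $\zeta_{v'}$, by \eqref{FF}. So it obeys the same estimate there. Also $u$ is Lipschitz and uniformly smooth along $W^{cs}$. By interpolation its derivative along $W^{cs}$ is H\"older with every exponent less than $1$. For $x\in B_t(v)$, the point $(g_x(y),y)$ is reached from a point of $B_{t-C}(v')$ by moving a distance $O^*(\epsilon)$ in a center stable leaf. Therefore
\[
u(g_x(y),y)=u(0,y)+\p_xu(0,y)\,g_x(y)+O^*(\epsilon^2).
\]
For $u=\Lambda^s$ the left side is $Dg_x(y)$. Integrating along rays, Gronwall's inequality shows that $g_x(y)$ is linear in $x$ up to $O^*(\epsilon^2)$. The other choice of $u$ then shows that $\psi_x(y)$ is affine in $x$ up to $O^*(\epsilon^2)$.

So $\sigma(\mathbf s)=O^*(\epsilon^2)$ in $C^0$ for every test $\sigma$ of order $1$ on $B_t(v)$. Also $\mathbf s(x)-\mathbf s(0)=O^*(\epsilon)$ in $C^0$. By interpolation both estimates hold in $C^7$. Let $\ell$ agree with $\mathbf s-\mathbf s(0)$ at one end of each principal axis of $B_t(v)$. This gives \eqref{exp}. Reversing time gives an expansion of $\mathbf u$, with remainder $\mathbf r'$, on the corresponding stable ellipsoid $B'_t(v)$.

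\emph{Step 3: the mixed term.} Let $\sigma,\sigma'$ be tests of order $4$ on $B_t(v)$ and $B'_t(v)$. Expand \eqref{E} to fourth order and apply $\sigma\otimes\sigma'$. Terms without $\mathbf r$ are killed by $\sigma$, and terms without $\mathbf r'$ by $\sigma'$. Terms with both and a further factor are $O^*(\epsilon^5)$, as is the remainder. Hence
\[
\p_1\p_2\mathcal E\big(\sigma'(\mathbf u),\sigma(\mathbf s)\big)=O^*(\epsilon^5).
\]
Since $f_y(0)=y$ and $g_x(0)=x$, the variations $\sigma'(f)$ and $\sigma(g)$ vanish at $0$. They do not move the intersection point, so the left side is $-\tr\big(\sigma'(Df_y(0))\,\sigma(Dg_x(0))\big)$.

The slope $Dg_x(0)$ is a smooth function of $(x,\zeta_v(x))$. A change of $\zeta$ by $\dot\zeta$ at $x=0$ tilts $E^s$ by the map $\pm\dot\zeta:E^s\cong(E^u)^*\to E^u$. With the estimate for $\zeta$ in Step 2, this gives $\sigma(Dg_x(0))=\pm\sigma(\zeta^\circ)+O^*(\epsilon^3)$. Let $\zeta'^\circ$ be the analogue of $\zeta^\circ$ on $W^s(v)$. We obtain
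\begin{equation}\label{five}
\langle\sigma(\zeta^\circ),\sigma'(\zeta'^\circ)\rangle=O^*(\epsilon^5),
\end{equation}
where the pairing is induced by $\omega$.

\emph{Step 4.} If the lemma fails, then by ergodicity it fails almost everywhere. The values $\sigma(\zeta^\circ)$, for tests of order $4$ on $B(v)$, then fill a ball about $0$ in $S^2E^u_v$, of natural radius $r(v)>0$. By the flip the same is true on stable leaves, with a radius $r'(v)$. By the ergodic theorem there are times $t\to\infty$ at which $r(v_t)$ and $r'(v_{-t})$ both exceed some $c>0$.

Choose Oseledets vectors $a\in E^u_v$ and $a'\in E^s_v$, of exponents $\la_d$ and $-\la_d$, with $\omega(a,a')\neq0$. Flow invariance of $\zeta^\circ$ gives tests on $B_t(v)$ and $B'_t(v)$ with
\[
\sigma(\zeta^\circ)=c\,\frac{a\otimes a}{|Dg^ta|^2},\qquad\sigma'(\zeta'^\circ)=c\,\frac{a'\otimes a'}{|Dg^{-t}a'|^2}.
\]
Their pairing is $e^{o(t)}\epsilon^4$, which contradicts \eqref{five}.
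\end{proof}

\begin{lem}\label{smooth}
Assume \eqref{ass}. Then $E^s$ and $E^u$ are $C^\infty$ on $SX$ for almost every $X$.
\end{lem}

\begin{proof}
Let $\RR=S^2(E^u)^*$. Let $\VV_v$ consist of the sections $P$ of degree at most $2$ for which $\langle P,\zeta^\circ\rangle$ is a polynomial on $B(v)$. As in Proposition \ref{nc}, recurrence shows that it is then a polynomial on the whole leaf. So $\VV$ is a polynomial system. Its value bundle $V$ is parallel, and is nonzero by Lemma \ref{onecomp}.

Near a typical point, sections in $\VV$ span $V$. So the restriction $\zeta^\circ|V$ is smooth there. The distance in the leaf to the set where it is not smooth grows under the flow. By recurrence that set is empty. The fourth derivative of $\zeta^\circ|V$ is a natural flow invariant tensor whose norm decays like $e^{(2b-4)t}$, so it vanishes. Thus $\langle Q,\zeta^\circ\rangle$ is a cubic polynomial for each constant $Q\in V$. Since $\zeta$ is uniformly bounded on bounded sets, $\langle Q,\zeta\rangle$ is uniformly smooth when $|Q|=1$.

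We show that $V$ is $h^s$-invariant. Take a typical pair $v'\in W^s(v)$, a unit vector $Q\in V_{v'_t}$, and $\theta\in(b-1,1)$. The tensor $(U-S)^{-1}$ is Lipschitz on $SX$, so
\[
\zeta_{v'_t}\circ\widetilde T_t=D\widetilde T_t\cdot\zeta_{v_t}+O(e^{-t}).
\]
Put $P=L_t^TQL_t$, with $L_t$ from Lemma \ref{approx}. Then $P(0)=h^sQ+O(e^{-\theta t})$. On $B(v_t)$ the function $\langle P,\zeta^\circ\rangle$ is within $O(e^{-\theta t})$ of a uniformly smooth function.

Fix a large integer $k$. There is a natural function $\kappa<\infty$ such that every section $P'$ of degree at most $2$ satisfies
\[
\dist(P',\VV_w)\leq\kappa(w)\sup_\sigma|\sigma(\langle P',\zeta^\circ\rangle)|,
\]
where $\sigma$ runs over tests of order $k$ on $B(w)$. By the ergodic theorem, for all large $t$ there is $s\in[t/k,2t/k]$ with $\kappa(v_{t+s})$ bounded. A test of order $k$ on $B_s(v_t)$ gives $\langle P,\zeta^\circ\rangle$ the value $O(e^{-\theta t}+e^{-ks})=O(e^{-\theta t})$. So the image of $P$ under $g^s$ is within $O(e^{-\theta t})$ of $\VV_{v_{t+s}}$. Pulling back multiplies distances by $O(e^{4bs})$. Hence
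\[
\dist(h^sQ,V_{v_t})=O(e^{-(\theta-8b/k)t}).
\]
For large $k$, Lemma \ref{orbit}(2) applies.

By Lemma \ref{orbit}(3), $V=\RR$. So $(U-S)^{-1}$, and hence $S$, is uniformly smooth along almost every unstable leaf. By continuity this holds along all unstable leaves of almost every $X$. It holds along center stable leaves by (H1). A function that is uniformly smooth along two transverse foliations with uniformly smooth leaves is smooth, by Journ\'e's lemma \cite{J}. Thus $S$ is smooth, and so is $U$ by the flip.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ent}]
Assume \eqref{ass}. By Lemma \ref{smooth}, $\p X$ is a smooth manifold and the pairing $\omega_{\xi\eta}$ is smooth. Let $\nabla^\eta$ be the flat connection of the affine structure on $\p X\setminus\{\eta\}$. Its parallel $1$-forms are $\omega(\cdot,\beta)$, $\beta\in T_\eta\p X$, so it depends smoothly on $\eta$. The derivative $\mathcal K=\p_\eta\nabla^\eta$ is essentially the curvature of Kanai's connection \cite{Kan}. Using $\omega$, we view it as a natural, smooth, flow invariant section of $\operatorname{Hom}(S^2E^u,E^u\otimes E^u)$.

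By parts (1) and (3) of Lemma \ref{orbit}, $\mathcal K$ is fixed by $SL(E^u)$. So for a scalar $c$,
\[
\mathcal K(\beta)(a,a')=c\,\big(\omega(a,\beta)a'+\omega(a',\beta)a\big).
\]
Integrate along a path from $\eta$ to $\eta'$ avoiding $\xi$. We find that $\nabla^{\eta'}-\nabla^{\eta}$ has the form $(a,a')\mapsto\vartheta(a)a'+\vartheta(a')a$ for a $1$-form $\vartheta$. The two connections therefore have the same unparametrized geodesics. So the transition map between their charts sends each line missing $p$ injectively into a line. But both ends of the image converge to $q$, which is impossible. This contradicts \eqref{ass} and proves the theorem.
\end{proof}

\end{document}
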